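\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ii}{\sqrt{-1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}

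\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}

\numberwithin{equation}{section}

\title[Wild harmonic bundles and irregular connections]{Descent of Wild Harmonic Bundles over Compact K\"ahler Manifolds and the Dimension of Irregular Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C07, 32Q15, 14F10, 34M35}
\keywords{wild harmonic bundle, irregular connection, differential Galois group, factorization theorem, compact K\"ahler manifold}

\begin{document}

\begin{abstract}
We prove that the adjoint bundle of a wild harmonic bundle on a compact K\"ahler manifold, with simple group \(G\) and non-nilpotent Higgs field, is pulled back from a projective variety of dimension at most the rank of \(G\), after a generically finite cover. The Higgs field may have poles of any order. We deduce the same bound for every irregular algebraic connection with simple adjoint differential Galois group. In particular, up to a finite cover and to factors that are regular singular or of rank one, an irreducible connection of rank \(r\) depends on at most \(r-1\) variables. This bound is sharp.
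\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

\subsection{Background}

Nonabelian Hodge theory connects Higgs bundles with flat bundles through
pluriharmonic metrics \cite{Sim92}. On a projective manifold with a normal
crossing divisor, Mochizuki constructed these metrics first for logarithmic
poles \cite{Moc06} and then for poles of arbitrary order
\cite{Moc11,Moc21}. Jiang and Li have recently removed projectivity for
logarithmic Higgs fields. They show that a polystable regular parabolic
Higgs sheaf on a compact K\"ahler pair has an adapted pluriharmonic metric,
provided that the parabolic degree and the second parabolic Chern character
number of each stable summand vanish \cite{JL}.

These existence theorems leave two questions about the objects themselves.
Which harmonic bundles on a K\"ahler manifold fail to come from a projective
variety? On how many variables can a harmonic bundle of given rank really
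depend?

Much is known for local systems. Corlette and Simpson classified the rank
two local systems on quasi-projective varieties \cite{CS}. Zuo showed that a
non-rigid Zariski dense representation of a projective fundamental group in
a simple group \(G\) virtually factors through a variety of dimension at
most the rank of \(G\) \cite{Zuo94,Zuo96}; see also Katzarkov \cite{Kat}.
Quasi-projective versions of this theory are developed in \cite{JZ,CDY}.
Campana, Claudon and Eyssidieux proved that semisimple representations of
compact K\"ahler groups virtually come from projective varieties \cite{CCE}.

An irregular connection is not determined by its monodromy, and these results
do not apply to it. Loray, Pereira and Touzet settled rank two: an irregular
flat \(\mathfrak{sl}_2\)-connection is virtually abelian or is projectively
pulled back from a curve \cite{LPT}. We know of no corresponding theorem in
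higher rank, even on projective varieties. This paper proves one for every
simple group. The proof works for harmonic bundles with arbitrary poles on
any compact K\"ahler manifold, and it always produces a projective base.

\subsection{Difficulties}

The first difficulty is the absence of a useful representation. An irregular
connection with group \(\mathrm{SL}_r\) may be rigid and have trivial
monodromy. There is then no action on a building to exploit. We work instead
with the angles between the generalized eigenspaces of the Higgs field. These
have to be estimated when the eigenvalues have poles of several different
orders at once.

The second and main difficulty is that the foliation defined by the
eigenvalues of the Higgs field has no reason to have closed leaves. For
holomorphic forms one can use Simpson's Lefschetz theorem \cite{Sim93}, or
integrate against the invariant transverse measure. For forms with poles,
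that measure has infinite mass. We therefore discard the eigenvalues and keep
only the cohomological constraint that they impose on a certain effective
divisor. This constraint is defined over \(\QQ\), so it can be conjugated by
\(\Aut(\CC)\).

The third difficulty is descent along noncompact fibers. On such a fiber a
flat section may grow exponentially. We need a theorem of the fixed part for
the sections that are parallel for the metric connection.

\subsection{Main results}

Let \(X\) be a connected compact K\"ahler manifold. A harmonic bundle
\((E,\theta,h)\) on a Zariski open subset of \(X\) is \emph{wild} if the
characteristic polynomial of \(\theta\) is meromorphic on \(X\). We make no
other assumption on the poles. On a generically finite cover, \(\theta\) has
distinct meromorphic eigenforms \(\lambda_1,\ldots,\lambda_m\). The
projections \(\pi_1,\ldots,\pi_m\) onto its generalized eigenspaces are the
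\emph{spectral projections}. Set
\[
 k=\dim_\QQ\sum_{i,j}\QQ\,(\lambda_i-\lambda_j)\le\rk E-1 .
\]
The remaining terminology is fixed in Section~\ref{sec:preliminaries}.

\begin{alphthm}\label{thm:A}
Let \((E,\theta,h)\) be a wild harmonic bundle on a Zariski open subset of
\(X\). There exist a cover \(\widetilde X\to X\), a fibration
\(f:\widetilde X\to Y\) onto a projective manifold with
\[
 \dim Y\le k,
\]
and a wild harmonic bundle \(\cA\) on a Zariski open subset of \(Y\), such
that \(f^*\cA\) is a harmonic subbundle of the pullback of \(\End E\)
containing all the spectral projections.
\end{alphthm}

A harmonic bundle has a reductive group \(G\), the complexification of its
holonomy in the sense of Definition~\ref{defn:group}. It becomes connected
on a cover. Each simple ideal \(\fs\) of its Lie algebra then defines a
harmonic subbundle \(E_\fs\subset\End E\).

\begin{alphthm}\label{thm:B}
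For each simple ideal \(\fs\), either the Higgs field of \(E_\fs\) is
nilpotent, or, on a cover of \(X\), the harmonic bundle \(E_\fs\) is pulled
back from a projective manifold of dimension at most \(\rk\fs\).
\end{alphthm}

The first alternative cannot be omitted, as the uniformizing variations of
Hodge structure on ball quotients show. We prove nothing about it here.
Theorems~\ref{thm:A} and~\ref{thm:B} apply in particular to the parabolic
Higgs sheaves of Jiang and Li. They show that the part of such a sheaf which
is neither abelian nor nilpotent always comes from a projective variety; see
Corollary~\ref{cor:parabolic}.

For connections with irregular singularities there is no exceptional case.
Let \(V\) be an algebraic integrable connection. On a cover where its
differential Galois group is connected, each simple quotient \(\fs\) of the
Lie algebra of that group defines a connection \(V_\fs\).

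\begin{alphthm}\label{thm:C}
Let \(V\) be an algebraic integrable connection of rank \(r\) on a smooth
complex algebraic variety. The following hold after passing to a finite
\'etale cover of a Zariski open subset.
\begin{enumerate}
\item Each \(V_\fs\) is either regular singular or the pullback of a
connection on a variety of dimension at most \(\rk\fs\).
\item If \(V\) is irreducible, it becomes a direct sum of connections of the
form
\[
 L\otimes R\otimes f^*W,
\]
where \(L\) has rank one, \(R\) is regular singular, and \(W\) is a
connection on a variety of dimension at most \(r-1\).
\end{enumerate}
\end{alphthm}

Thus an irregular connection with group \(\mathrm{SL}_r\), \(\mathrm{Sp}_{2g}\)
or \(E_8\) depends on at most \(r-1\), \(g\) or \(8\) variables, whatever the
dimension of the variety and the order of the poles. The bound \(r-1\) is
attained for every \(r\ge2\); see Subsection~\ref{subsec:sharp}.

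\subsection{Outline of the proof}

All three theorems are deduced from the behavior of the function
\[
 \psi=\log\sum_j|\pi_j|_h^2 .
\]
It is plurisubharmonic, and it is constant on a submanifold exactly when the
spectral projections are parallel there.

\medskip
\noindent\textit{The poles of \(\psi\).}
A variant of Simpson's main estimate \cite{Sim90} bounds the spectral
projections on a disc in terms of a lower bound for the gaps between the
eigenvalues. No upper bound is needed. It follows that \(\psi\) has only
logarithmic poles, and that these lie along divisors on which some form
\(\lambda_i-\lambda_j\) is regular and restricts to zero. A pole of the Higgs
field, of whatever order, does not by itself produce a pole of \(\psi\).

\medskip
\noindent\textit{A Liouville theorem.}
Theorem~\ref{thm:liouville} says that any plurisubharmonic function with
poles of this kind is constant along a fibration over a projective base of
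dimension at most \(k\). We first replace the meromorphic forms by
meromorphic functions and holomorphic forms. We then enlarge the base as far
as possible, using first integrals as in the Castelnuovo--de Franchis lemma.
On the resulting fibers, the Levi form of \(\psi\) singles out a canonical
space of holomorphic forms. Conjugation by \(\Aut(\CC)\) shows that this space
comes from a complex torus. If the torus were nontrivial, a pole of \(\psi\)
would give a divisor on it and hence one more first integral.

\medskip
\noindent\textit{Descent.}
The disc estimate also bounds the nilpotent part of the Higgs field. With this
bound we show that sections which are parallel along the fibers remain so
after transverse differentiation. This gives Theorem~\ref{thm:A}. For a
simple Lie algebra, one nonzero section of this kind generates the whole
bundle, which gives Theorem~\ref{thm:B}. Mochizuki's metric transfers the
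result to connections.

\subsection{Organization of the paper}

The terminology is collected in Section~\ref{sec:preliminaries}, and the
estimates for \(\psi\) in Section~\ref{sec:growth}. The Liouville theorem
occupies Section~\ref{sec:liouville}, which does not involve harmonic bundles
and can be read on its own. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in
Section~\ref{sec:descent}, and Theorem~\ref{thm:C} in
Section~\ref{sec:connections}.

\section{Definitions and conventions}\label{sec:preliminaries}

Manifolds are connected unless they arise as fibers. A \emph{general} point is
a point outside a proper closed analytic subset. The letter \(U\) denotes a
dense Zariski open subset of \(X\), which we shrink when convenient. Norms of
endomorphisms are Hilbert--Schmidt norms, and
\(dd^c=\frac{\ii}{2\pi}\partial\bar\partial\).

\begin{defn}[Covers and fibrations]\label{defn:covers}
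A \emph{cover} of \(X\) is a surjective generically finite holomorphic map
from a compact K\"ahler manifold. A \emph{model} is a cover of degree one. A
\emph{fibration} is a surjective holomorphic map with connected fibers. A
subvariety is \emph{horizontal} if it maps onto the base.

Finitely many meromorphic functions on \(X\) define, by resolution and Stein
factorization, a fibration from a model of \(X\) onto a projective manifold
\(Y\). Its function field \(\CC(Y)\) consists of the meromorphic functions on
\(X\) that are algebraic over the given ones.
\end{defn}

\begin{defn}[Harmonic bundles]\label{defn:harmonic}
Let \((E,\theta)\) be a Higgs bundle on \(U\), with a Hermitian metric \(h\)
and Chern connection \(\nabla\). It is a \emph{harmonic bundle} if
\[
 D^\zeta=\nabla+\zeta^{-1}\theta+\zeta\theta^\dagger
\]
is flat for every \(\zeta\in\CC^*\). The metric is then real analytic. A
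\emph{harmonic subbundle} is a subbundle preserved by \(\nabla\), \(\theta\)
and \(\theta^\dagger\). A section is \emph{invariant} along a submanifold if
these three operators annihilate it in all directions tangent to that
submanifold. These notions also apply to tensor bundles. On \(\End E\), the
Higgs field acts by the commutator.
\end{defn}

\begin{defn}[The group of a harmonic bundle]\label{defn:group}
Fix \(x\in U\). Let \(K\subset\mathrm U(E_x)\) be the closed subgroup generated
by the holonomy of \(\nabla\) and by the parallel transports to \(x\) of the
operators \(\exp(\theta_v-\theta_v^\dagger)\), where \(v\) is any tangent vector
of type \((1,0)\). The \emph{group} \(G\) of \(E\) is the complexification of
\(K\). Harmonic subbundles of tensor bundles correspond to
\(G\)-subrepresentations. Passing to a cover replaces \(G\) by a subgroup of
finite index. On the cover defined by \(\pi_1(U)\to K/K^\circ\), the group is
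connected.
\end{defn}

\begin{defn}[Annihilated divisors]\label{defn:annihilate}
A meromorphic one-form \(\beta\) \emph{annihilates} a prime divisor \(C\) if
\(\beta\) has no pole along \(C\) and its pullback to \(C\) is zero.
\end{defn}

We use the following standard consequence of the Hitchin equation. If \(s\) is
a holomorphic section with \(\theta s=0\), then in each complex direction \(v\)
\begin{equation}\label{eq:bochner}
 \partial_v\partial_{\bar v}|s|^2=|\nabla_vs|^2+|\theta_v^\dagger s|^2 .
\end{equation}
Hence \(\log|s|^2\) is plurisubharmonic, and \(s\) is invariant along every
complex submanifold on which \(|s|\) is constant. We also use that a
plurisubharmonic function which is bounded above on a Zariski open subset of a
compact manifold is constant.

\section{Spectral projections and their growth}\label{sec:growth}

\subsection{The spectral cover}

Let \((E,\theta,h)\) be wild of rank \(r\). The closure of its spectral variety
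in the projective completion of \(T^*X\) is analytic. Resolving a suitable
component of its \(r\)-fold fiber product gives a cover of \(X\) on which the
eigenforms are single valued. We replace \(X\) by this cover.

\begin{setup}\label{setup:spectral}
The eigenforms \(\lambda_1,\ldots,\lambda_m\) are meromorphic on \(X\). On
\(U\) they are holomorphic and pointwise distinct, and
\[
 E=\bigoplus_jE_j,\qquad \theta=\sum_j\lambda_j\pi_j+\nu,
\]
where \(\nu\) has nilpotent values and commutes with each \(\pi_j\). Put
\[
 \Phi=\{\lambda_i-\lambda_j:i\ne j\},\qquad
 \psi=\log\sum_j|\pi_j|^2\ge0 .
\]
\end{setup}

The projections are holomorphic and commute with \(\theta\). So \(\psi\) is
smooth and plurisubharmonic on \(U\), by \eqref{eq:bochner}.

The forms \(\lambda_j\) are closed. Indeed
\((\rk E_j)\lambda_j=\Tr(\theta\pi_j)\) and \(\partial_h\theta=0\), so
\((\rk E_j)\,d\lambda_j=-\Tr(\theta\wedge\partial_h\pi_j)\). This trace is zero,
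because \(\theta\) is block diagonal and \(\partial_h\pi_j\) is off-diagonal for
the decomposition \(\im\pi_j\oplus\ker\pi_j\).

\subsection{An estimate on the disc}

The method of the next lemma is that of Simpson's main estimate
\cite{Sim90}. For good wild harmonic bundles, Mochizuki proves much finer
asymptotics \cite[Chapter~7]{Moc11}. We need a statement whose constants do not
depend on the size of the eigenvalues, and we prove it directly.

\begin{lem}\label{lem:disc}
Let \((E,A\,dw,h)\) be a harmonic bundle of rank \(r\) on the unit disc. Let
\(E=\bigoplus_{j=1}^mE_j\) be a holomorphic decomposition with projections
\(\pi_j\). Suppose that
\[
 A=\sum_j\mu_j\pi_j+N,
\]
where the \(\mu_j\) are holomorphic functions and \(N\) is nilpotent and
commutes with every \(\pi_j\).
\begin{enumerate}
\item If \(|\mu_i-\mu_j|\ge\delta\) on the disc for all \(i\ne j\), with
\(0<\delta\le1\), then \(|\pi_j|(0)\le C\delta^{-C}\), where \(C\) depends only
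on \(r\).
\item If \(|\pi_j|\le M\) on the disc for all \(j\), then \(|N|(0)\) is bounded
in terms of \(r\) and \(M\).
\end{enumerate}
\end{lem}

\begin{proof}
Write \(\Delta=\partial_w\partial_{\bar w}\). The positive constants \(c\) and
\(C\) depend only on \(r\). The curvature of \(E\) is \(-[A,A^\dagger]\).

\smallskip
\noindent\textit{Step 1: angles between invariant subbundles.}
Let \(F\) be an \(A\)-invariant holomorphic subbundle, and let \(e_F\) be a
holomorphic frame of \(\det F\). The Gauss--Codazzi formula gives
\begin{equation}\label{eq:gauss}
 \Delta\log|e_F|^2=|b_F|^2+|a_F|^2 .
\end{equation}
Here \(b_F\) is the second fundamental form and \(a_F:F^\perp\to F\) is the
off-diagonal block of \(A\). For \(F=E\) both terms vanish.

For \(j<m\), put \(F_j=E_1\oplus\cdots\oplus E_j\),
\(F_j'=E_{j+1}\oplus\cdots\oplus E_m\), and
\[
 \phi_j=\log\frac{|e_{F_j}|^2|e_{F_j'}|^2}{|e_{F_j}\wedge e_{F_j'}|^2}.
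\]
Let \(P_j=\pi_1+\cdots+\pi_j\), and let \(B_j:F_j^\perp\to F_j\) be its
off-diagonal block. Then \(e^{\phi_j}=\det(1+B_j^\dagger B_j)\). Consequently
\begin{equation}\label{eq:angle}
 \phi_j\ge0,\qquad r^{-1}|P_j|^2\le e^{\phi_j}\le|P_j|^{2r}.
\end{equation}
By \eqref{eq:gauss}, the sum \(\phi=\sum_j\phi_j\) satisfies
\[
 \Delta\phi\ge S:=\sum_{j<m}\bigl(|b_{F_j}|^2+|a_{F_j}|^2\bigr).
\]

\smallskip
\noindent\textit{Step 2: the nilpotent parts.}
Set \(F_0=0\) and \(F_m=E\). Give \(F_j/F_{j-1}\) the quotient metric, and let
\(N_j\) be the endomorphism induced on it by \(N\). The curvature of this
quotient differs from \(-[N_j,N_j^\dagger]\) by a term of norm at most \(CS\).
Since \(N_j\) is nilpotent, \(|[N_j,N_j^\dagger]|^2\ge c|N_j|^4\). The Bochner
formula for the holomorphic section \(N_j\) therefore gives
\[
 \Delta\log(1+|N_j|^2)
 \ge\frac{c|N_j|^4-CS|N_j|^2}{1+|N_j|^2}
 \ge c|N_j|^2-C-CS .
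\]

Choose an orthonormal basis that refines the flag \(F_\bullet\) and makes \(A\)
upper triangular. Let \(\tau\) be the norm of the strictly upper triangular
part. Then \(\sum_j|N_j|^2\le\tau^2\le\sum_j|N_j|^2+S\). For a sufficiently large
constant \(C_0\ge1\), the function
\[
 u=C_0\phi+\sum_j\log(1+|N_j|^2)
\]
thus satisfies
\begin{equation}\label{eq:u-lower}
 \Delta u\ge c\,\tau^2-C .
\end{equation}

\smallskip
\noindent\textit{Step 3: the Ahlfors lemma.}
Assume the hypothesis of (1). The projection \(\pi_j\) is the integral of the
resolvent of \(A\) over the circle of radius \(\delta/2\) about \(\mu_j\). Expand
the resolvent as a finite Neumann series in the strictly upper triangular
part. This gives \(|\pi_j|\le C((1+\tau)/\delta)^r\). By \eqref{eq:angle},
\[
 u\le C+C\log\frac{1+\tau}{\delta}.
\]
Together with \eqref{eq:u-lower}, this yields
\(\Delta u\ge c\,\delta^2e^{cu}-C\). The Ahlfors lemma, applied to \(u+C|w|^2\),
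gives \(u(0)\le C+C\log(1/\delta)\). Assertion (1) now follows from
\eqref{eq:angle}.

Under the hypothesis of (2), the function \(\phi\) is bounded in terms of \(r\)
and \(M\). Hence \(u\le C(r,M)+r\log(1+\tau^2)\). The same argument bounds
\(u(0)\), and therefore each \(|N_j|(0)\). The isomorphism
\(E_j\to F_j/F_{j-1}\) and its inverse have operator norm at most \(M\), and
\(N=\sum_jN\pi_j\). This proves (2).
\end{proof}

\subsection{The poles of \texorpdfstring{\(\psi\)}{psi}}

\begin{prop}\label{prop:poles}
Retain Setup~\ref{setup:spectral}. Let \(C\) be a prime divisor in a model of
\(X\), with local equation \(z\) at a general point. Near that point,
\[
 \psi=O\bigl(1+\log(1/|z|)\bigr).
\]
If no member of \(\Phi\) annihilates \(C\), then \(\psi\) is bounded near that
point.
\end{prop}

\begin{proof}
Take coordinates \((z,t_2,\ldots,t_n)\) centered at the point, so that
\(\{z\ne0\}\subset U\) in the chart. Each \(\beta\in\Phi\) has the form
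\[
 \beta=z^{m_\beta}\Bigl(g_1\frac{dz}z+\sum_{a\ge2}g_a\,dt_a\Bigr),
 \qquad m_\beta\in\mathbb Z,
\]
where the \(g_a\) are holomorphic and do not all vanish at the origin. The form
\(\beta\) annihilates \(C\) exactly when \(m_\beta\ge1\).

Choose a vector field \(\xi=\epsilon_1z\partial_z+\sum_a\epsilon_a\partial_{t_a}\),
with small constant coefficients, such that \(z^{-m_\beta}\beta(\xi)\) is
nonzero at the origin for every \(\beta\in\Phi\). Through each nearby point
\((z,t)\) with \(z\ne0\), the flow of \(\xi\) defines a holomorphic map from the
unit disc into \(U\). Along it, the first coordinate varies by a bounded
factor. The eigenvalues of \(\theta(\xi)\) on this disc therefore differ by at
least a fixed multiple of \(|z|^{m_+}\), where
\(m_+=\max(0,\max_\beta m_\beta)\). Both assertions follow from
Lemma~\ref{lem:disc}(1).
\end{proof}

\section{A Liouville theorem for plurisubharmonic functions}
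\label{sec:liouville}

In this section \((X,\omega)\) is any compact K\"ahler manifold of dimension
\(n\).

\begin{thm}\label{thm:liouville}
Let \(\psi\ge0\) be a smooth plurisubharmonic function on \(U\). Let \(\Phi\) be a
finite set of nonzero closed meromorphic one-forms, spanning a \(\QQ\)-vector
space \(Q\) of dimension \(k\). Assume that \(\psi\) and \(\Phi\) satisfy the
conclusions of Proposition~\ref{prop:poles} for every prime divisor in every
model of \(X\). Then there is a fibration from a model of \(X\) onto a projective
manifold of dimension at most \(k\), such that \(\psi\) is constant on its
general fibers.
\end{thm}

\subsection{Polar divisors and admissible fibrations}

Work on any model, again denoted by \(X\). Let \(s\) be the canonical section of
the divisorial part of \(X\setminus U\), with a smooth metric. For large \(M\),
the function \(\psi+M\log|s|^2\) is quasi-plurisubharmonic on \(U\). It is
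bounded above near the general point of each boundary divisor, so it extends
to a quasi-plurisubharmonic function on \(X\).

We apply Siu's decomposition and the support theorem
\cite[Chapter~III]{Dem}, and use \(\psi\ge0\). This gives finitely many prime
divisors \(Z_i\), numbers \(c_i>0\), and a closed positive current \(\alpha\)
such that
\begin{equation}\label{eq:alpha}
 \alpha|_U=dd^c\psi,\qquad
 \{\alpha\}=\sum_ic_i\{Z_i\},\qquad
 \psi\le C-\sum_ic_i\log|s_{Z_i}|^2 ,
\end{equation}
and \(\alpha\) has no mass on \(X\setminus U\). We call the \(Z_i\) the
\emph{polar divisors}. Each of them is annihilated by a member of \(\Phi\). By
the inequality in \eqref{eq:alpha}, a polar divisor on a higher model maps
into some \(Z_i\).

\begin{setup}\label{setup:fibration}
Let \(f:X\to Y\) be a fibration from a model onto a projective manifold of
dimension \(d\). Choose K\"ahler resolutions \(\widetilde Z_i\) of the horizontal
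polar divisors. Choose a Zariski open set \(Y^\circ\) that avoids the images of
the other polar divisors, and over which \(X\) and the \(\widetilde Z_i\) are
smooth. Let \(F\) and \(R_i\) be the fibers of \(X\) and \(\widetilde Z_i\) over a
point of \(Y^\circ\). Put
\[
 H=\im\bigl(H^1(X,\QQ)\longrightarrow H^1(F,\QQ)\bigr).
\]
This is a rational Hodge structure of weight one.

A class on \(X\) that restricts to zero on one fiber over \(Y^\circ\) does so on
all of them, and the same holds for \(\widetilde Z_i\). Hence \(H\), and the
definitions below, do not depend on the point of \(Y^\circ\). We regard the
elements of \(H^{1,0}\) as holomorphic one-forms along the fibers. For
\(\Lambda\subset H^{1,0}\), let \(\rk\Lambda\) be the dimension of their span at
a general point of \(X\). Let \(\ker\Lambda\) be their common kernel in the
relative tangent sheaf.
\end{setup}

\begin{defn}[Annihilating and degenerate subspaces]\label{defn:admissible}
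Let \(\Gamma\subset H_\CC\) be a complex subspace of dimension \(p\).
\begin{enumerate}
\item \(\Gamma\) is \emph{annihilating} if the restriction
\(\Gamma\to H^1(R_i,\CC)\) has nonzero kernel for every horizontal polar
divisor \(Z_i\).
\item \(\Gamma\) is \emph{degenerate} if the cup product of a basis of \(\Gamma\)
vanishes in \(H^p(R_i,\CC)\) for every horizontal polar divisor \(Z_i\).
\end{enumerate}
The fibration \(f\) is \emph{admissible} if there is an annihilating subspace
\(\Lambda\subset H^{1,0}\) with \(d+\rk\Lambda\le k\).
\end{defn}

An annihilating subspace is degenerate. The zero subspace is degenerate
exactly when there are no horizontal polar divisors. Our aim is to find an
admissible fibration for which this is the case.

\begin{lem}\label{lem:exists}
An admissible fibration exists.
\end{lem}

\begin{proof}
\noindent\textit{Step 1: rational classes.}
Shrink \(U\) so that the members of \(Q\) are holomorphic on it. Choose a
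\(\QQ\)-linear map \(\ell:\CC\to\QQ\), and define
\[
 \kappa:Q\longrightarrow H^1(U,\QQ),\qquad
 \kappa(\beta)=(\mathrm{id}\otimes\ell)[\beta],
\]
where \([\beta]\in H^1(U,\QQ)\otimes\CC\) is the de Rham class. As \(\Phi\) is
finite, we may choose \(\ell\) so that \(\kappa(\beta)\ne0\) for every
\(\beta\in\Phi\) with \([\beta]\ne0\).

The residues of \(\kappa(\beta)\) along the boundary divisors form a
homologically trivial \(\QQ\)-divisor \(\sum_jr_jD_j\). By the
\(\partial\bar\partial\)-lemma, there is a real function \(\varphi_\beta\) with
\(dd^c\varphi_\beta=\sum_jr_j[D_j]\). Subtracting the class of
\(\frac1{2\pi}\im\partial\varphi_\beta\) removes the residues. Thus
\begin{equation}\label{eq:decomposition}
 \kappa(\beta)=\Bigl[\re\eta_\beta+\frac1{2\pi}\im\partial\varphi_\beta\Bigr]
\end{equation}
for a unique holomorphic one-form \(\eta_\beta\) on \(X\). This form depends
\(\QQ\)-linearly on \(\beta\).

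\smallskip
\noindent\textit{Step 2: the fibration.}
Put
\[
 Q_0=\{\beta:[\beta]=0\}\subset Q_1=\{\beta:\eta_\beta=0\}\subset Q .
\]
A form \(\beta\in Q_0\) has a meromorphic primitive \(g_\beta\). For
\(\beta\in Q_1\), choose a positive integer \(N\) such that \(N\kappa(\beta)\) is
integral. Then \(f_\beta=\exp(N\int\partial\varphi_\beta)\) is a single-valued
meromorphic function. It is nonconstant if \(\kappa(\beta)\ne0\).

Take a basis of \(Q_0\) and extend it to a basis of \(Q_1\). Use the functions
\(g_\beta\) for the first group of basis vectors, and \(f_\beta\) for the second.
They define a fibration \(f\) with \(d\le\dim Q_1\), and \(\CC(Y)\) contains all
the functions \(g_\beta\) and \(f_\beta\). Let \(\Lambda\subset H^{1,0}\) be the
complex span of the images of the \(\eta_\beta\). Then
\(\dim\Lambda\le k-\dim Q_1\).

\smallskip
\noindent\textit{Step 3: the horizontal polar divisors.}
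Let \(Z\) be such a divisor, annihilated by \(\beta\in\Phi\). A nonconstant
element of \(\CC(Y)\) cannot be constant on \(Z\). In particular
\(\beta\notin Q_0\), and so \(\kappa(\beta)\ne0\).

The class \([\beta]\) extends across a Zariski open subset \(Z^\circ\) of \(Z\)
and restricts to zero on \(Z^\circ\). These are rational linear conditions, so
\(\kappa(\beta)\) satisfies them too. Pull \eqref{eq:decomposition} back to a
resolution of \(Z\). The residues of the pullback vanish, so \(\varphi_\beta\) is
pluriharmonic on the whole resolution, and hence constant. It follows that
\(\eta_\beta\) pulls back to zero as well.

If \(\beta\in Q_1\), the nonconstant function \(f_\beta\) would be constant on
\(Z\). Hence \(\eta_\beta\ne0\). If \(\eta_\beta\) vanished on the general fiber of
\(f\), it would be the pullback of a nonzero form on \(Y^\circ\). Such a form
cannot annihilate a horizontal divisor. So \(\eta_\beta\) is a nonzero element
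of \(\Lambda\) that vanishes on the fibers of \(Z\), and \(\Lambda\) is
annihilating.
\end{proof}

\subsection{A maximal fibration}

From now on, \(f\) is an admissible fibration for which \(d\) is as large as
possible. Put \(e=k-d\).

\begin{lem}\label{lem:maximal}
Let \(\Lambda\subset H^{1,0}\) be annihilating, with \(\rk\Lambda\le e\).
\begin{enumerate}
\item If \(g\) is a meromorphic function on \(X\) and \(dg\) vanishes on
\(\ker\Lambda\), then \(g\) is constant on the general fiber of \(f\).
\item Every \(\mu\in H^{1,0}\) that vanishes on \(\ker\Lambda\) belongs to
\(\Lambda\). Moreover \(\rk\Lambda=\dim\Lambda\).
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that \(g\) contradicts (1). Adjoining \(g\) to \(\CC(Y)\) gives a
fibration \(f':X'\to Y'\) on a higher model, with \(\dim Y'=d+1\). The image
\(\Lambda'\) of \(\Lambda\) on the new fibers has rank \(\rk\Lambda-1\). We show
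that \(\Lambda'\) is annihilating, which contradicts the maximality of \(d\).

Let \(Z'\) be a polar divisor of \(X'\) that is horizontal for \(f'\). It maps
into a polar divisor \(Z_i\), which is horizontal for \(f\). Choose a
holomorphic form \(\eta\) on \(X\) representing a nonzero element of \(\Lambda\)
that vanishes on \(R_i\). A local primitive of \(\eta\) is locally constant on the
general fibers of \(Z_i\) over \(Y\). Hence \(\eta\) vanishes on the general fibers
of \(Z'\) over \(Y\), and a fortiori on those over \(Y'\).

It remains to see that \(\eta\) is nonzero in \(\Lambda'\). Otherwise
\(\eta=f'^*\eta'\) over a Zariski open subset of \(Y'\). Since \(Z'\) maps onto
\(Y'\), the form \(\eta'\) then vanishes on the general fibers of \(Y'\) over
\(Y\). Thus \(\eta\) vanishes on \(F\), contrary to its choice. This proves (1).

For (2), choose \(\eta_1,\ldots,\eta_p\in\Lambda\) that form a basis of the span
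of \(\Lambda\) at a general point. Along the fibers, \(\mu=\sum_ag_a\eta_a\) with
meromorphic functions \(g_a\) on \(X\). All these forms are closed, so
\(\sum_adg_a\wedge\eta_a=0\) along the fibers. Wedging with all but one of the
\(\eta_a\) shows that each \(dg_a\) vanishes on \(\ker\Lambda\). By (1), the \(g_a\)
are constant on a general fiber. Therefore \(\mu\) is a constant linear
combination of the \(\eta_a\) in \(H^{1,0}\). This applies in particular to every
\(\mu\in\Lambda\).
\end{proof}

The next lemma relates degeneracy to the Levi form of \(\psi\). Write
\(U_y=U\cap f^{-1}(y)\).

\begin{lem}\label{lem:positivity}
Let \(O\subset Y^\circ\) be open. Let \(\mu_1(y),\ldots,\mu_p(y)\in H^{1,0}\) be
linearly independent and depend holomorphically on \(y\in O\). Put
\[
 T(y)=\bigwedge_{a=1}^p\ii\,\mu_a(y)\wedge\overline{\mu_a(y)} .
\]
Then \(\alpha\wedge T(y)=0\) on \(U_y\) for all \(y\in O\) if and only if the span
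of the \(\mu_a(y)\) is degenerate for all \(y\in O\).
\end{lem}

\begin{proof}
If \(p\ge n-d\), both conditions hold for reasons of degree. Suppose
\(p<n-d\), and lift \(H^{1,0}\) linearly to holomorphic forms on \(X\). Let
\(\sigma\) be a smooth nonnegative form of top degree with compact support in
\(O\). The form
\[
 \Omega=T(f(x))\wedge f^*\sigma\wedge\omega^{n-d-p-1}
\]
is smooth and semipositive on \(X\). It is closed, because the derivatives in
\(y\) are annihilated by \(f^*\sigma\). By \eqref{eq:alpha},
\[
 \int_U\alpha\wedge\Omega=\sum_ic_i\int_{Z_i}\Omega ,
\]
and every integrand is nonnegative. The left side vanishes for all \(\sigma\)
exactly when the first condition holds. The right side vanishes for all
\(\sigma\) exactly when \(\mu_1(y)\wedge\cdots\wedge\mu_p(y)\) is zero on the fiber
over \(y\) of each horizontal \(\widetilde Z_i\), for all \(y\in O\). A holomorphic
form on a compact K\"ahler manifold is zero if and only if its class is zero,
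so this is the second condition.
\end{proof}

The form \(\alpha\) is semipositive. At a point where the \(\mu_a(y)\) are
independent, the equation \(\alpha\wedge T(y)=0\) therefore says that their
common kernel lies in the kernel of \(\alpha|_{U_y}\).

\begin{prop}\label{prop:canonical}
There is a degenerate subspace \(\Lambda_0\subset H^{1,0}\) with the following
property. If \(\Lambda\subset H^{1,0}\) is annihilating and \(\dim\Lambda\le e\),
then \(\Lambda_0\) is contained in every degenerate subspace of \(\Lambda\). In
particular \(\Lambda_0\subset\Lambda\).
\end{prop}

\begin{proof}
Consider the coherent subsheaves of the relative tangent sheaf which, on a
Zariski open set, lie in the kernel of the restriction of \(\alpha\) to the
fibers. A sum of two such subsheaves is again one. Hence there is a largest
saturated one, \(\cK\). Since \(\alpha\) is closed, the bracket of two local
sections of \(\cK\) lies in the same kernel. By maximality, \(\cK\) is
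involutive. Define
\[
 \Lambda_0=\{\mu\in H^{1,0}:\mu\text{ vanishes on }\cK\}.
\]

Let \(\Lambda\) be as in the statement. Such a subspace exists, by
admissibility and Lemma~\ref{lem:maximal}(2). By the same lemma, a basis
\(\eta_1,\ldots,\eta_q\) of \(\Lambda\) is pointwise independent at a general
point. Lemma~\ref{lem:positivity} gives \(\ker\Lambda\subset\cK\). After
reordering the basis, the annihilator of \(\cK\) therefore has a generic frame
\[
 \eta_a+\sum_{b>p}g_{ab}\eta_b,\qquad 1\le a\le p,
\]
where the \(g_{ab}\) are meromorphic on \(X\).

Let \(v\) be a local section of \(\ker\Lambda\). The Lie derivative \(L_v\) along
the fibers annihilates the closed forms \(\eta_b\). It preserves the annihilator
of \(\cK\), because \(v\in\cK\) and \(\cK\) is involutive. Hence \(v(g_{ab})=0\). By
Lemma~\ref{lem:maximal}(1), the functions \(g_{ab}\) depend only on \(y\in Y\).

The annihilator of \(\cK\) is thus spanned, along a general fiber, by a
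\(p\)-dimensional subspace \(\Lambda(y)\subset\Lambda\) that depends holomorphically
on \(y\). By Lemma~\ref{lem:positivity}, these subspaces are degenerate. Fix one
of them, \(\Lambda(y_0)\), and apply the lemma in the other direction to the
constant family \(\Lambda(y_0)\). It gives \(\ker\Lambda(y_0)\subset\cK\), and the
two sheaves have the same rank. So \(\Lambda(y_0)\subset\Lambda_0\). Conversely,
\(\Lambda_0\subset\Lambda\) by Lemma~\ref{lem:maximal}(2), and generic independence
then gives \(\Lambda_0=\Lambda(y_0)\). In particular \(\Lambda_0\) is degenerate.

Finally, let \(\Lambda_1\subset\Lambda\) be degenerate.
Lemma~\ref{lem:positivity} gives \(\ker\Lambda_1\subset\cK\). The elements of
\(\Lambda_0\) therefore lie in the pointwise span of \(\Lambda_1\), and
\(\Lambda_0\subset\Lambda_1\) by generic independence.
\end{proof}

\subsection{Rationality}

Put \(p=\dim\Lambda_0\).

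\begin{prop}\label{prop:rational}
The subspace \(\Lambda_0\oplus\overline{\Lambda_0}\subset H_\CC\) is defined over
\(\QQ\).
\end{prop}

\begin{proof}
Let \(\cP\) be the set of pairs of complex subspaces
\(\Gamma_0\subset\Gamma\subset H_\CC\) such that
\[
 \begin{gathered}
 \dim\Gamma_0=p,\qquad \dim\Gamma\le e,\\
 \Gamma_0\text{ is degenerate},\qquad \Gamma\text{ is annihilating}.
 \end{gathered}
\]
It is a closed subset of a finite union of flag varieties. The restriction
maps and the cup products are defined over \(\QQ\), so \(\cP\) is stable under
\(\Aut(\CC)\). Hence the subspace
\[
 W=\sum_{(\Gamma_0,\Gamma)\in\cP}\Gamma_0
\]
is defined over \(\QQ\). It contains \(\Lambda_0\), and therefore
\(\overline{\Lambda_0}\). We show that
\(\Gamma_0\subset\Lambda_0\oplus\overline{\Lambda_0}\) for every pair in \(\cP\).

\smallskip
\noindent\textit{Step 1: split pairs.}
Suppose first that
\[
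 \Gamma=\Lambda'\oplus\overline{\Lambda''},\qquad
 \Gamma_0=\Lambda_0'\oplus\overline{\Lambda_0''},
\]
where \(\Lambda_0'\subset\Lambda'\) and \(\Lambda_0''\subset\Lambda''\) are
subspaces of \(H^{1,0}\). Restriction preserves Hodge types and commutes with
conjugation. Hence \(\Lambda=\Lambda'+\Lambda''\) is annihilating, of dimension at
most \(e\).

We claim that \(\Lambda_1=\Lambda_0'+\Lambda_0''\) is degenerate. Let \(\iota\) be
the product of a basis of \(\Lambda_0'\cap\Lambda_0''\). Complete it to products
\(\iota\wedge\xi'\) and \(\iota\wedge\xi''\) of bases of \(\Lambda_0'\) and
\(\Lambda_0''\). The class of
\(\iota\wedge\xi'\wedge\bar\iota\wedge\overline{\xi''}\) vanishes on \(R_i\).
Multiplying by \(\xi''\wedge\overline{\xi'}\), we find that
\(\gamma\wedge\bar\gamma\) is exact on \(R_i\), where
\(\gamma=\iota\wedge\xi'\wedge\xi''\). Integration against a power of a K\"ahler
form gives \(\gamma=0\) on \(R_i\). This proves the claim.

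Proposition~\ref{prop:canonical} now gives \(\Lambda_0\subset\Lambda_1\). Since
\(\dim\Lambda_1\le p\), equality holds. Thus \(\Lambda_0'\) and \(\Lambda_0''\) lie in
\(\Lambda_0\).

\smallskip
\noindent\textit{Step 2: arbitrary pairs.}
Let \(t\in\CC^*\) act by \(t\) on \(H^{1,0}\) and trivially on \(H^{0,1}\). This
action preserves \(\cP\), because restriction and cup product are morphisms of
Hodge structures. The limits of a pair as \(t\to\infty\) and as \(t\to0\) are
split pairs in \(\cP\). The first limit of \(\Gamma_0\) contains the projection of
\(\Gamma_0\) to \(H^{1,0}\). The second contains its projection to \(H^{0,1}\). By
Step~1, these projections lie in \(\Lambda_0\) and \(\overline{\Lambda_0}\),
respectively.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
We show that \(p=0\). Suppose that \(p\ge1\), and fix an annihilating subspace
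\(\Lambda\subset H^{1,0}\) of dimension at most \(e\).

Consider the kernel of \(H^1(X,\QQ)\to H\), and the inverse image of the
rational structure on \(\Lambda_0\oplus\overline{\Lambda_0}\). These two Hodge
substructures define quotients
\[
 \Alb(X)\longrightarrow T_1\longrightarrow T_0 .
\]
With the saturated lattices, the kernel \(B\) of \(T_1\to T_0\) is a complex
torus of dimension \(p\). The map \(X\to T_0\) is constant on the general fibers
of \(f\), so it factors through \(Y\). We obtain a map
\[
 a:X\longrightarrow P=Y\times_{T_0}T_1
\]
to a principal \(B\)-bundle over \(Y\). The invariant forms along the fibers of
\(P\) pull back to \(\Lambda_0\). Since \(\rk\Lambda_0=p\), the map \(a\) is
surjective. Since \(\Lambda_0\) is degenerate, the image of each \(R_i\) has
dimension at most \(p-1\).

Suppose that some horizontal polar divisor maps onto a divisor
\(\Theta\subset P\). As \(\Theta\) is horizontal, there is \(b\in B\) whose
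translates \(\Theta_b\) and \(\Theta_{-b}\) differ from \(\Theta\). By the theorem of
the square, the line bundle of
\[
 \Theta_b+\Theta_{-b}-2\Theta
\]
is trivial on every fiber of \(P\). It is therefore the pullback of a line
bundle on \(Y\), which has a nonzero meromorphic section because \(Y\) is
projective. We obtain a meromorphic function on \(P\) with a pole along
\(\Theta\). Its pullback \(g\) to \(X\) is nonconstant on the general fiber, and
\(dg\) vanishes on \(\ker\Lambda_0\supset\ker\Lambda\). This contradicts
Lemma~\ref{lem:maximal}(1).

Hence the image of every \(R_i\) has dimension at most \(p-2\). For \(p=1\), this
means that there are no horizontal polar divisors. In all cases, every
hyperplane in \(\Lambda_0\) is degenerate, which contradicts
Proposition~\ref{prop:canonical}.

Thus \(p=0\). The zero subspace is degenerate, so there are no horizontal polar
divisors. By \eqref{eq:alpha}, the function \(\psi\) is bounded on \(U_y\) for
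\(y\in Y^\circ\), and hence constant there. Admissibility gives \(d\le k\).
\end{proof}

\section{Descent of harmonic bundles}\label{sec:descent}

We return to Setup~\ref{setup:spectral}. By Proposition~\ref{prop:poles} and
Theorem~\ref{thm:liouville}, after a change of model there is a fibration
\(f:X\to Y\) onto a projective manifold, with \(\dim Y\le k\), such that \(\psi\)
is constant on the general fibers.

After further blow-ups, we may assume that \(X\setminus U\) is a simple normal
crossing divisor. Shrink \(Y^\circ\) so that, over it, \(f\) is a submersion on
\(X\) and on every stratum of this divisor. We also arrange that \(\psi\) is
constant on each fiber \(U_y\), \(y\in Y^\circ\). These fibers are connected. A
holomorphic vector field on an open subset of \(Y^\circ\) lifts, near each point
of \(X\) above it, to a logarithmic vector field.

\subsection{A theorem of the fixed part}

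A smooth section of \(\End E\) over \(U\cap f^{-1}(O)\), where
\(O\subset Y^\circ\) is open, will be called \emph{basic} if it is invariant along
every fiber. Products and adjoints of basic sections are basic. The spectral
projections are basic, by \eqref{eq:bochner}.

\begin{prop}\label{prop:fixed-part}
Let \(s\) be basic, let \(\xi\) be a holomorphic vector field on \(O\), and let
\(\tilde\xi\) be a local holomorphic lift of \(\xi\). Then the sections
\[
 [\theta_{\tilde\xi},s],\qquad
 [\theta_{\tilde\xi}^\dagger,s],\qquad
 \nabla_{\tilde\xi}s,\qquad
 \nabla_{\overline{\tilde\xi}}\,s
\]
are independent of the lift and are basic.
\end{prop}

\begin{proof}
Independence of the lift follows from the invariance of \(s\) along the fibers.

\smallskip
\noindent\textit{Step 1: the Higgs field.}
Put \(t=[\theta_{\tilde\xi},s]\). Along a fiber \(U_y\), this section is
holomorphic. It is annihilated by the Higgs field of the fiber, because
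\(\theta\wedge\theta=0\). We show that it is bounded on \(U_y\).

The sections \(s_{ij}=\pi_is\pi_j\) are basic, and
\begin{equation}\label{eq:t}
 t=\sum_{i,j}(\lambda_i-\lambda_j)(\tilde\xi)\,s_{ij}+[\nu_{\tilde\xi},s].
\end{equation}
The norms of \(s\) and \(s_{ij}\) are constant on \(U_y\). Suppose that \(s_{ij}\) is
nonzero on \(U_y\), and hence on the nearby fibers. For a vertical vector \(v\) we
have
\[
 0=[\theta_v,s_{ij}]=(\lambda_i-\lambda_j)(v)\,s_{ij}+[\nu_v,s_{ij}].
\]
Since \(\ad\nu_v\) is nilpotent, the closed form \(\lambda_i-\lambda_j\) vanishes
on these fibers. It is therefore pulled back from a neighborhood of \(y\), and
\((\lambda_i-\lambda_j)(\tilde\xi)\) is constant on \(U_y\). Thus the sum in
\eqref{eq:t} is bounded.

For the last term, work near a point of \(f^{-1}(y)\setminus U\) and take
\(\tilde\xi\) logarithmic. Its flow defines discs in \(U\) of a fixed radius
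through all nearby points of \(U\). The projections \(\pi_j\) are uniformly
bounded on these discs, because \(\psi\) is a continuous function of the base
point. Lemma~\ref{lem:disc}(2) bounds \(\nu_{\tilde\xi}\) near the chosen point.

So \(t\) is bounded on \(U_y\). By \eqref{eq:bochner} its norm is constant and it
is invariant along \(U_y\). Applying this to \(s^\dagger\) and taking adjoints
shows that \([\theta_{\tilde\xi}^\dagger,s]\) is basic too.

\smallskip
\noindent\textit{Step 2: the connection.}
Let \(v\) be a vertical vector field, of either type. The bracket
\([v,\tilde\xi]\) is vertical and \(D^\zeta\) is flat, so
\(D^\zeta_vD^\zeta_{\tilde\xi}s=0\). Now
\[
 D^\zeta_{\tilde\xi}s=\nabla_{\tilde\xi}s+\zeta^{-1}[\theta_{\tilde\xi},s],
\]
and the last term is basic. Hence \(D^\zeta_v\nabla_{\tilde\xi}s=0\) for every
\(\zeta\in\CC^*\). Comparing powers of \(\zeta\) shows that \(\nabla_{\tilde\xi}s\) is
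basic. The conjugate direction is treated in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For \(x\in U\), let \(\widetilde\cA_x\subset\End E_x\) be the span of the values at
\(x\) of all sections obtained from the \(\pi_j\) by repeatedly applying
\(\nabla\), \(\theta\) and \(\theta^\dagger\) along analytic vector fields. All the
data are real analytic. Taylor expansion along analytic paths shows that
these subspaces are preserved by parallel transport. They therefore form a
harmonic subbundle \(\widetilde\cA\), which contains the \(\pi_j\).

By Proposition~\ref{prop:fixed-part}, the bundle \(\widetilde\cA\) is spanned by
basic sections over each coordinate neighborhood in \(Y^\circ\). Basic sections
are parallel along the connected fibers. Those that lie in \(\widetilde\cA\) are
therefore the smooth sections of a vector bundle \(\cA\) on \(Y^\circ\), and
\(\widetilde\cA=f^*\cA\). The inner product of two basic sections is constant on
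the fibers, so the metric descends. The operators \(\nabla\), \(\theta\) and
\(\theta^\dagger\) descend by Proposition~\ref{prop:fixed-part}. As \(f\) is a
submersion, \(\cA\) is harmonic. Its eigenforms pull back to differences
\(\lambda_i-\lambda_j\), so it is wild.
\end{proof}

A harmonic subbundle of \(\widetilde\cA\) is parallel. It is therefore also
spanned by basic sections, and it descends to \(Y^\circ\) as well.

\subsection{Simple Lie algebras}

\begin{prop}\label{prop:simple}
Let \(E\) be a wild harmonic bundle with an invariant Lie bracket, whose fibers
are isomorphic to a simple Lie algebra \(\fs\). Assume that \(E\) has no nonzero
proper harmonic subbundle on any cover, and that \(\theta\) is not nilpotent.
Then, on a cover, \(E\) is pulled back from a projective manifold of dimension
at most \(\rk\fs\).
\end{prop}

\begin{proof}
The bracket is invariant, so each \(\theta_v\) is a derivation and lies in
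\(\ad E\). At a point \(x\), the semisimple parts of the commuting operators
\(\theta_v\) lie in one Cartan subalgebra. The covectors \(\lambda_j(x)\) are
obtained by evaluating the roots, and zero, on these semisimple parts. They
span a \(\QQ\)-vector space of dimension at most \(\rk\fs\). Choose \(x\) outside
the zeros of the countably many nonzero rational combinations of the
\(\lambda_j\). We conclude that \(k\le\rk\fs\).

Apply Theorem~\ref{thm:A}. For some \(v\), the semisimple part
\(\sum_j\lambda_j(v)\pi_j\) of \(\theta_v\) is nonzero. It belongs both to \(\ad E\)
and to \(\widetilde\cA\). Thus \(\ad E\cap\widetilde\cA\) is a nonzero harmonic
subbundle of \(\ad E\simeq E\), and it must be all of \(\ad E\). Hence \(E\) is
spanned by sections that are invariant along the fibers, and it descends.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Pass to a cover on which \(G\) is connected. It remains the same on every
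further cover. The representation \(\fs\) of \(G\) is irreducible and its bracket
is \(G\)-invariant. The eigenforms of \(E_\fs\) are among those of \(\End E\), so
\(E_\fs\) is wild. If its Higgs field is not nilpotent,
Proposition~\ref{prop:simple} applies.
\end{proof}

\begin{cor}\label{cor:parabolic}
Let \(D\) be a simple normal crossing divisor in a compact K\"ahler manifold
\((X,\omega)\) of dimension \(n\ge2\). Let \((E_*,\theta)\) be a polystable regular
parabolic Higgs sheaf on \((X,D)\). Assume that each stable summand has
parabolic degree zero, and that its second parabolic Chern character has zero
pairing with \(\omega^{n-2}\). Then Theorems~\ref{thm:A} and~\ref{thm:B} hold for
\((E|_{X\setminus D},\theta)\) with its adapted pluriharmonic metric.

If \(X\) has no nonconstant meromorphic function, then on a cover this harmonic
bundle is a direct sum of harmonic subbundles, on each of which \(\theta\) is the
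sum of a scalar form and a nilpotent field.
\end{cor}

\begin{proof}
The metric exists by the second main theorem of \cite{JL}. The Higgs field is
logarithmic, so the harmonic bundle is wild. A cover has the same algebraic
dimension as \(X\). Under the last hypothesis \(Y\) is therefore a point, and the
spectral projections are invariant.
\end{proof}

\section{Irregular connections}\label{sec:connections}

Connections in this section are algebraic and integrable. We consider them
over the function field of the variety, so covers of a smooth projective model
correspond to finite extensions of that field. A finite extension replaces the
differential Galois group by a subgroup of finite index, and a suitable one
makes the group connected.

\subsection{Harmonic metrics and algebraic descent}

We use Mochizuki's correspondence between semisimple connections and wild
harmonic bundles in the following form.

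\begin{thm}[{\cite[Section~16.2 and Theorem~19.4.1]{Moc11}}]\label{thm:mochizuki}
Let \(V\) be a semisimple connection on a Zariski open subset of a projective
manifold. After shrinking the open set, the analytic flat bundle of \(V\) is
\((E,D^1)\) for a wild harmonic bundle \((E,\theta,h)\) with the following
properties.
\begin{enumerate}
\item In algebraic frames of \(V\), the matrices of \(h\) and \(h^{-1}\) have at most
polynomial growth along the boundary.
\item If \(\theta\) is nilpotent, then \(V\) is regular singular.
\item Every horizontal algebraic section of a tensor bundle of \(V\) is
invariant.
\end{enumerate}
\end{thm}

Property (1) expresses that \(V\) is the prolongation of the harmonic bundle by
sections of moderate growth. Property (2) holds because a nilpotent Higgs
field is tame. Property (3) is the compatibility of the correspondence with
tensor products and morphisms. By (1), a flat section of bounded norm is
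algebraic. The same is true for tensor bundles, after pullback to a cover, and
after restriction to a general fiber.

\begin{lem}\label{lem:algebraic-descent}
Let \(f:X\to Y\) be a fibration of projective manifolds. A connection \(V\) on
\(X\) that is algebraically trivial on the general fibers of \(f\) is the pullback
of a connection on \(Y\). Horizontal tensors descend with it.
\end{lem}

\begin{proof}
A very general fiber, with its connection, is abstractly isomorphic to the
geometric generic fiber. Horizontal sections commute with extension of the
field of constants. Hence the space \(W\) of rational sections of \(V\) that are
horizontal over \(Y\) satisfies \(W\otimes_{\CC(Y)}\CC(X)=V\). By integrability,
covariant differentiation along a lift of a vector field on \(Y\) preserves
\(W\). This defines the connection on \(W\). A horizontal tensor is horizontal
over \(Y\), so it is a tensor on \(W\).
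\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Pass to a cover on which the differential Galois group \(G\) is connected.

\smallskip
\noindent\textit{Step 1: simple quotients.}
The connection \(V_\fs\) is irreducible on every cover and has a horizontal Lie
bracket. Let \(E\) be the harmonic bundle associated with it by
Theorem~\ref{thm:mochizuki}. The bracket is invariant, by (3). The orthogonal
projection onto a harmonic subbundle of \(E\), on any cover, is flat and
bounded. It is therefore algebraic, and so it is zero or the identity.

Suppose that \(V_\fs\) is irregular. By (2), the Higgs field is not nilpotent,
and Proposition~\ref{prop:simple} applies. We obtain a cover and a fibration
onto a projective manifold of dimension at most \(\rk\fs\). The cover is K\"ahler
and Moishezon, hence projective. Along a general fiber, \(E\) is spanned by
invariant sections. These are flat and have constant norm, so they are
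algebraic. Lemma~\ref{lem:algebraic-descent} proves (1).

\smallskip
\noindent\textit{Step 2: irreducible connections.}
If the original connection is irreducible, then \(G\) is reductive. Its simple
ideals have total rank at most \(r-1\). Choose a cover on which all the
fibrations of Step~1 are defined. Their product gives a fibration
\(f:X\to Y\), with \(\dim Y\le r-1\), such that every irregular \(V_\fs\) is trivial
on its general fibers.

Write the adjoint group of \(G\) as \(G_1\times G_2\). Here \(G_1\) is the product of
the simple factors for which \(V_\fs\) is regular, and \(G_2\) is the product of
the others. For an irreducible summand \(V'\) of \(V\) we have
\[
 \End V'=\mathcal B_1\otimes\mathcal B_2 ,
\]
where \(\mathcal B_i\) is an algebra with connection, given by an action of \(G_i\)
on a matrix algebra. The adjoint representation of \(G_i\) is faithful and
generates all its representations. Hence \(\mathcal B_1\) is regular singular,
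and \(\mathcal B_2\) is trivial on the general fibers of \(f\). By
Lemma~\ref{lem:algebraic-descent}, \(\mathcal B_2=f^*\mathcal B\) for a central
simple algebra with connection \(\mathcal B\) over \(\CC(Y)\).

After finite extensions of \(\CC(Y)\) and \(\CC(X)\), the algebras \(\mathcal B\) and
\(\mathcal B_1\) are matrix algebras. Every derivation of a matrix algebra over
its center is induced by a unique trace-free matrix. Therefore
\(\mathcal B=\End W\) and \(\mathcal B_1=\End R\), for connections \(W\) and \(R\) with
trivial determinant. The connection \(R\) is regular singular, because its
tensor power of order \(\rk R\) is a representation of the Galois group of
\(\End R\). Finally, the homomorphisms of \(\End V'\)-modules from
\(R\otimes f^*W\) to \(V'\) form a connection \(L\) of rank one, and
\(V'=L\otimes R\otimes f^*W\). This proves (2).
\end{proof}

\subsection{Sharpness of the bound}\label{subsec:sharp}

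Let \(r\ge2\), and let \(V\) be the rank \(r\) connection on \(\CC^{r-1}\) whose
solutions are the Airy integrals
\[
 \int e^{P_t(x)}\,dx,\qquad
 P_t(x)=x^{r+1}+t_{r-1}x^{r-1}+\cdots+t_1x .
\]
Its monodromy is trivial. Its differential Galois group contains
\(\mathrm{SL}_r\), as is already the case on a general line in the direction of
\(t_1\), by Katz \cite[Section~4.2]{Katz}.

Every algebraic curve in \(\CC^{r-1}\) has a branch going to infinity. Along
this branch we can write \(P_t(sx)=s^{r+1}P_{t'}(x)\), where \(s\to\infty\) and
\(t'\) has a nonzero finite limit \(t'_\infty\). In the rescaled monomial frame, the
leading term of the connection is a constant multiple of \(s^r\,ds\) times
multiplication by \(P_{t'_\infty}\) in its Jacobian algebra. The eigenvalues of
this operator are the critical values of \(P_{t'_\infty}\). They are not all
equal, since \(t'_\infty\ne0\). Thus \(\End V\) is irregular along every curve in
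\(\CC^{r-1}\). In any decomposition as in Theorem~\ref{thm:C}(2), the map \(f\) must
therefore be generically finite, and its target has dimension \(r-1\).

\section*{AI Disclosure}
This manuscript was written by an AI system. It has not been checked by a human
referee.

\end{document}
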